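\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{notation}{Notation}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\cone}{cone}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ham}{\mathrm{ham}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A sharp Frankel inequality for symplectic torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a symplectic torus action on a closed $2n$-manifold
has a fixed point, then the codimension of its largest Hamiltonian
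subtorus is at most the number of directions in which the Hodge index
theorem fails on the reduced spaces. This number is zero for an
$(n-1)$-torus, which is Kim's theorem, and it is $b^+-1$ for an
$(n-2)$-torus. The bound is attained in all dimensions. We also
construct $(n-2)$-torus actions with $(n-1)!$ fixed points and no
Hamiltonian circle. The case $n=3$ is a circle action on a
six-manifold with exactly two fixed points, and answers a question of
Jang and Tolman.
\end{abstract}

\maketitle

\section{Introduction}\label{section: 1}

Frankel proved that a K\"ahler circle action with a fixed point is
Hamiltonian \cite{Fr}. McDuff proved the same for symplectic circle
actions in dimension four, and gave a counterexample in dimension six
\cite{M}. Kim extended her theorem to $(n-1)$-torus actions on
$2n$-manifolds \cite{Kim}, and Henigman and Karshon recently weakened
the fixed point hypothesis to a null-homotopic orbit map \cite{HK}.
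For smaller tori these statements are false. One can still ask how
much of the torus a fixed point forces to be Hamiltonian, and we give
a sharp bound for tori of every dimension.

Let a torus $T$ act effectively and symplectically on a closed
connected symplectic manifold $(M^{2n},\omega)$. Let $T_\ham$ be the
largest subtorus whose action is Hamiltonian. Let $T_0$ be the
subtorus whose Lie algebra is spanned by the kernel of the map
$\pi_1(T)\to\pi_1(M)$ given by an orbit. It contains every subtorus
which has a fixed point, and in particular $T_\ham$.

We assume that the orbits are isotropic, which is automatic if there
is a fixed point or the orbit map is null-homotopic. We also assume
that the group of periods of the action is discrete. This can always
be achieved by a small perturbation of $\omega$ which changes neither
$T_\ham$ nor $T_0$ (Lemma~\ref{lemma: perturbation}). The regular
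reduced spaces are then closed symplectic orbifolds $X$ of dimension
$2c$, where $c=n-\dim T$. For $c\ge2$, the \emph{Hodge defect}
$\delta$ of the action is the largest dimension of a subspace
$E\subset H^2(X;\R)$ such that
\begin{equation}\label{eq: defect}
\int_X e\,a^{c-1}=0\quad\text{and}\quad\int_X e^2a^{c-2}\ge0
\qquad\text{for all } e\in E,
\end{equation}
where $a$ is a reduced symplectic class or a limit of such classes.
For $c\le1$ we put $\delta=0$. The precise definition is given in
Section~\ref{section: 2}.

\begin{theorem}\label{theorem: inequality}
For an action as above,
$$\dim T_0-\dim T_\ham\le\delta .$$
In particular, if the action has a fixed point, then $T_\ham$ has
codimension at most $\delta$. Here $\delta=0$ if $\dim T\ge n-1$, and
$\delta=b^+(X)-1$ for any regular reduced space $X$ if $\dim T=n-2$.
\end{theorem}

The case $\dim T\ge n-1$ gives the theorems of Kim and of Henigman and
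Karshon. In all the remaining dimensions the inequality is optimal.

\begin{theorem}\label{theorem: sharp}
Let $1\le r\le k\le n-2$. There is an effective symplectic action of a
$k$-torus on a closed connected $2n$-manifold which has fixed points,
and for which both $\delta$ and the codimension of $T_\ham$ are equal
to $r$.
\end{theorem}

Products of copies of McDuff's example only reach the codimension
$c/2$. By Theorem~\ref{theorem: sharp}, the codimension is already
unbounded for $c=2$, so no function of $c$ can take the place of
$\delta$. This remains true if the fixed points are required to be
isolated.

\begin{theorem}\label{theorem: isolated}
For each $n\ge3$, there is an effective symplectic action of an
$(n-2)$-torus on a closed connected $2n$-manifold which has exactly
$(n-1)!$ fixed points and no Hamiltonian circle subgroup. For $n=3$
and any coprime positive integers $a,b$, the weights at the two fixed
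points can be taken to be $\{a,b,-a-b\}$ and $\{-a,-b,a+b\}$.
\end{theorem}

The first non-Hamiltonian circle action with isolated fixed points is
due to Tolman, and has $32$ of them \cite{T}. Jang and Tolman lowered
the number to $10$, and asked whether two fixed points are possible in
dimension six \cite{JT}. Theorem~\ref{theorem: isolated} answers this,
and realizes all the weights permitted by Pelayo and Tolman \cite{PT}.

Several earlier results rest on log-concavity of the
Duistermaat--Heckman function. Graham derived it from the Hodge index
theorem in the K\"ahler case \cite{Gr}, Cho and Kim proved it for
$c=1$ \cite{CK}, and Lin proved it for $c=2$ and $b^+=1$ \cite{Lin}. A
periodic log-concave function is constant. This is used to detect
Hamiltonian actions in \cite{CHS} for semifree circle actions on
six-manifolds with $b^+=1$ reduced spaces, in \cite{LP} for $c=2$ in
the presence of a commuting two-torus with symplectic orbits, and in
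\cite{HK} for $c=1$. We use the same function, but it need not be
log-concave or constant when $\delta>0$, and we study its minima
instead.

Section~\ref{section: 2} fixes notation and describes the
Duistermaat--Heckman function near a minimum.
Theorem~\ref{theorem: inequality} is proved in
Section~\ref{section: 3}, and the other two theorems in
Section~\ref{section: 4}. The examples are torus fibrations over
surfaces. Their singular fibers are symplectic versions of Mumford's
degenerate abelian varieties \cite{Mu}. We close them up by writing
the monodromy as a product of commutators, a device familiar from
Lefschetz fibrations \cite{EKKOS}.

\section{Local description of Duistermaat--Heckman functions}
\label{section: 2}

Cohomology has real coefficients. We identify the Lie algebra $\ft$ of
$T$ with its dual by an inner product. The \emph{group of periods}
$\Pi\subset\ft$ consists of the functionals
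$b\mapsto\int_\gamma\iota_{b_M}\omega$, where $\gamma$ is a loop in
$M$. The functions $\omega(b_M,b'_M)$ are constant, so the orbits are
isotropic if and only if $[\omega]$ pulls back to zero in $H^2(T)$.
The following lemma is standard; compare \cite[Lemma 1]{M} and
\cite{HK}.

\begin{lemma}\label{lemma: perturbation}
The Hamiltonian elements of $\ft$ form the Lie algebra of a subtorus
$T_\ham$, which is the same for all invariant symplectic forms. If the
orbits are isotropic, then $\omega$ is a limit of invariant symplectic
forms with isotropic orbits and discrete group of periods.
\end{lemma}

\begin{proof}
Let $b\in\ft$ be Hamiltonian for $\omega$. Its Hamiltonian is a
Morse--Bott function with even indices, so $H^1(M)$ injects into
$H^1(F)$, where $F$ is the minimum. Let $b'$ be tangent to the closure
of $\exp(\R b)$, and let $\omega'$ be any invariant symplectic form.
The closed form $\iota_{b'_M}\omega'$ vanishes on $F$, and hence is
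exact. This proves the first claim. For the second, approximate
$[\omega]$ by rational classes in the kernel of $H^2(M)\to H^2(T)$.
The periods of a rational class are rational with respect to the
lattice of $T$, so they form a discrete group.
\end{proof}

Until the end of Section~\ref{section: 3}, the orbits are isotropic
and $\Pi$ is discrete. Then there is an invariant generalized moment
map $M\to\ft/\Pi$. Pulling back the covering $\ft\to\ft/\Pi$, we get a
connected Hamiltonian $T$-manifold $\tM$ with $\tM/\Pi=M$, and a
proper $\Pi$-equivariant moment map $\mu:\tM\to\ft$.

\begin{notation}
Put $\Delta=\mu(\tM)$, and let $V=\ft_\ham^\perp$ be the span of
$\Pi$. Regular values are always taken in $\Delta$. The reduced space
at a regular value $\eta$ is $(X_\eta,\omega_\eta)$. We identify $\ft$
with $H^2_T(\mathrm{pt})$ by sending a weight to the equivariant Euler
class of its representation. So, $v\in\ft$ defines a class, also
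denoted by $v$, on every $T$-space. On an orbit $T\cdot x$ this class
is the orthogonal projection of $v$ to $\ft_x=H^2_T(T\cdot x)$. On a
regular level it is denoted by
$$\kappa_\eta(v)\in H^2_T(\mu^{-1}(\eta))=H^2(X_\eta).$$
\end{notation}

We recall three standard facts. First, by the local normal form (see
\cite{LT}), a neighborhood of $T\cdot x$ is modeled on
$T\times_{T_x}(\ft_x^\perp\times\C^m)$, where $m=c+\dim\ft_x$. Let
$\alpha_1,\dots,\alpha_m\in\ft_x$ be the weights of $\C^m$, and put
$s_j=\pi|z_j|^2$. Then
$$\mu([t,\nu,z])=\mu(x)+L(\nu,s),\qquad
L(\nu,s)=\nu+\sum_j s_j\alpha_j .$$
The map $(\nu,s)$ sends the Liouville measure to a positive multiple
of the Lebesgue measure on $O=\ft_x^\perp\times\R^m_{\ge0}$. We call
$K_x=L(O)$ the \emph{local cone} at $x$.

Second, a proper moment map on a connected manifold has connected
fibers and closed convex image, and it is open onto its image
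\cite{HNP}, \cite{BK}. Hence $\Delta\subset\mu(x)+K_x$, and the two
sets agree near $\mu(x)$. The same holds for each component $F$ of the
fixed set of a nontrivial subtorus. These components form a locally
finite family, each $\mu(F)$ lies in an affine hyperplane, and the
union of the $\mu(F)$ is the set of critical values.

Call a ball $B$ with center $\xi$ and closure in $\Int\Delta$
\emph{small} if each $\mu(F)$ meeting $B$ agrees in $B$ with
$\xi+K_F$ for a polyhedral cone $K_F$. Every $\xi\in\Int\Delta$ is the
center of a small ball. The regular values in it have finitely many
components, each invariant under contraction toward $\xi$. We call
them the \emph{chambers at} $\xi$.

Third, let $f$ be the density of the push-forward of the Liouville
measure by $\mu$. By \cite{DH}, the reduced spaces over a chamber $C$
are identified along paths, compatibly with the maps $\kappa_\eta$,
and
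\begin{equation}\label{eq: DH}
[\omega_{\eta+v}]=[\omega_\eta]+\kappa_\eta(v),\qquad
f(\eta+v)=\frac1{c!}\int_{X_\eta}
\bigl([\omega_\eta]+\kappa_\eta(v)\bigr)^c
\end{equation}
for $\eta,\eta+v\in C$. We write $\ker\kappa_C$ for the common kernel
of the $\kappa_\eta$, $\eta\in C$.

\begin{definition}
A \emph{limit class} on $X_\eta$ is a class
$a=[\omega_\eta]+\kappa_\eta(\xi-\eta)$, where $\xi\in\Int\Delta$ and
all points of the segment $[\eta,\xi]$, except possibly $\xi$, are
regular values. For $c\ge2$, the Hodge defect $\delta$ is the largest
dimension of a subspace satisfying \eqref{eq: defect}, over all
regular reduced spaces and all limit classes on them.
\end{definition}

The next lemma is a form of Graham's observation that $f$ bends
downward at interior walls \cite{Gr}.

\begin{lemma}\label{lemma: semiconcave}
On $\Int\Delta$, the function $f$ is positive and is locally the sum
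of a concave function and a smooth function. In particular, it is
locally Lipschitz.
\end{lemma}

\begin{proof}
Let $\mu(x)=\xi\in\Int\Delta$. Then $K_x=\ft$, so there is a relation
$\sum l_j\alpha_j=0$ with all $l_j>0$. Hence $L$ is surjective on the
span of each facet of $O$. Also, $\mu^{-1}(\xi)$ contains points with
all $z_j\ne0$. There $\mu$ is a submersion, so $f$ has a positive
lower bound near $\xi$.

Take a partition of unity subordinate to such local models, and
average each term over $T$ and the arguments of the $z_j$. This writes
$f$ near $\xi$ as a finite sum of translates of $L_*(\phi\,1_O)$,
where $\phi\ge0$ is smooth with compact support. For
$v=\nu+\sum t_jl_j\alpha_j$ with $\nu\in\ft_x^\perp$, the relation
gives
$$\partial_v^2=\partial_\nu^2+2\partial_\nu\partial_{v-\nu}
-\sum_{i<j}l_il_j(t_i-t_j)^2\partial_{\alpha_i}\partial_{\alpha_j}.$$
Apply this to $L_*(\phi\,1_O)$, using
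$\partial_{\alpha_i}L_*=L_*\partial_{s_i}$. No variable $s_i$ is
differentiated twice. So we obtain push-forwards of bounded compactly
supported densities on $O$ and its facets, which are bounded
functions, minus push-forwards of nonnegative measures on the faces of
codimension two. Thus the distribution $\partial_v^2f$ is bounded
above near $\xi$, uniformly for $|v|=1$.
\end{proof}

\begin{lemma}\label{lemma: b+}
If $c=2$, then $\delta=b^+(X_\eta)-1$ for every regular value $\eta$.
\end{lemma}

\begin{proof}
A limit class has $\int a^2=2f(\xi)>0$. So the intersection form on
$a^\perp$ is nondegenerate with $b^+-1$ positive squares, and this is
the largest dimension of a positive semidefinite subspace.

It remains to see that $b^+(X_\eta)$ does not depend on $\eta$;
compare \cite{Lin}. Join two regular values by a generic path in
$\Int\Delta$. When the path crosses a wall, the reduced space changes
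by weighted blow-ups and blow-downs along symplectic suborbifolds
\cite{GS}, \cite{Go}. In dimension four, a blow-up along a surface
does not change the underlying space. A blow-up at a point replaces a
cone on a rational homology sphere by a neighborhood of a curve of
negative square. Neither changes $b^+$.
\end{proof}

Next, fix a regular value $\eta$. The critical set of $|\mu-\eta|^2$
is the disjoint union of the nonempty sets
$F\cap\mu^{-1}(\eta+\beta)$, where $\beta\in\ft$ and $F$ is a
component of the zero set $\tM^\beta$ of the vector field of $\beta$.
These sets are compact and connected. Let $d(\beta,F)$ be the number
of indices $j$ with $\ip{\alpha_j}{\beta}<0$ at a point of $F$.

\begin{lemma}\label{lemma: Kirwan}
Let $U=\{|\mu-\eta|<\rho\}$, and let $\mathcal K$ be the kernel of the
restriction $H^2_T(U)\to H^2_T(\mu^{-1}(\eta))$.
\begin{enumerate}
\item[i.] The dimension of $\mathcal K$ is at most the number of
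critical components in $U$ with $d(\beta,F)=1$.
\item[ii.] An element of $\mathcal K$ which vanishes on every orbit is
zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Kirwan's Morse theory for the proper function $|\mu-\eta|^2$
\cite[Sections 4, 5, 9, 10]{Kir}. Let $U_-\subset U_+$ be the sublevel
sets just below and above a critical value. Then $H^*_T(U_+,U_-)$ is
the sum, over the critical components $N$ at that value, of the groups
$H_T^{*-2d}(N)$. The map from such a summand to $H^*_T(N)$ is
multiplication by the Euler class of the bundle of negative weights.

If $\beta\ne0$ and $x\in N$, then $-\beta=\eta-\mu(x)\in K_x$, so
$d\ge1$. Hence the kernel of $H^2_T(U_+)\to H^2_T(U_-)$ is spanned by
one Thom class for each $N$ with $d=1$. This class restricts to a
nonzero weight on an orbit in $N$, and to zero on the other components
at that value. A low sublevel set retracts to $\mu^{-1}(\eta)$, so
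both claims follow by induction over the critical values.
\end{proof}

We say that $v\in\ft$ is \emph{trivial at} $\xi$ if it vanishes in the
equivariant cohomology of the preimage of a neighborhood of $\xi$. The
following lemma is the main point of the proof. It says that at a
minimum of $f$, a Chern class which vanishes in one chamber vanishes
all around.

\begin{lemma}\label{lemma: minimum}
Let $C$ be a chamber at $\xi\in\Int\Delta$, and let
$v\in\ker\kappa_C$. If $t\mapsto f(\xi+tv)$ has a local minimum at
$t=0$, then $v$ is trivial at $\xi$.
\end{lemma}

\begin{proof}
We may assume that $\xi=0$. Let $B$ be the small ball, put
$Z=\mu^{-1}(0)$, and fix $w\in C$.

\emph{Step 1: distinguished weights.}
Let $\mathcal E$ be the set of pairs $e=(\beta,F)$, where $F$ is a
component of $\tM^\beta$ meeting $Z$, such that $d(\beta,F)=1$ and
$w+\beta\in K_F$. For $x\in F\cap Z$, let $i(e,x)$ be the index of the
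unique weight which is negative on $\beta$, and put
$$K_{e,x}=\ft_x^\perp+\cone\{\alpha_j\mid j\ne i(e,x)\}.$$
We have $w+\beta\in K_F\subset K_{e,x}\cap\beta^\perp$, and $\beta$ is
nonnegative on $K_{e,x}$. So $w+\beta$ is the point of $K_{e,x}$
nearest to $w$, and
\begin{equation}\label{eq: outside}
\ip{w}{\beta}=-|\beta|^2<0,\qquad w\notin K_{e,x}.
\end{equation}
In particular, $x$ and $i(e,x)$ determine $\beta$, and hence $e$.
Since only finitely many $F$ meet $Z$, the set $\mathcal E$ is finite.

For $x\in Z$, let $I_x$ be the set of the indices $i(e,x)$ for all
$e=(\beta,F)$ with $x\in F$. By \eqref{eq: outside},
\begin{equation}\label{eq: indispensable}
w=L(\nu,s),\ (\nu,s)\in O\quad\Longrightarrow\quad
s_i>0\ \text{ for all } i\in I_x .
\end{equation}
Since $K_x=\ft$, Carath\'eodory's theorem gives such an expression for
$w$ which involves only linearly independent weights. Therefore, the
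$\alpha_i$, $i\in I_x$, are linearly independent.

\emph{Step 2: symplectic divisors.}
Let $e=(\beta,F)\in\mathcal E$. Choose an invariant compatible metric.
In the normal bundle of $F\cap\mu^{-1}(B)$, take the subbundle on
which $\beta$ has positive weights, and let $D_e$ be the image of a
thin open disk bundle in it under the exponential map. Then $D_e$ is
an invariant symplectic submanifold of codimension two. On its compact
closure we have $\ip{\mu}{\beta}\ge0$, with equality only on $F$.
Hence $\overline{D_e}\cap Z=F\cap Z\subset D_e$. The local model of
$D_e$ at $x\in F\cap Z$ is that of $\tM$ with the coordinate
$z_{i(e,x)}$ omitted, so its local cone is $K_{e,x}$.

Take $\rho>0$ small, and $\eta=\epsilon w$ with $\epsilon>0$ and
$|\eta|<\rho$. Let $B'\subset B$ be the open ball of radius $\rho$
about $\eta$, and put $U=\mu^{-1}(B')$. Note that $0\in B'$. We
replace $D_e$ by $D_e\cap U$. By compactness, if $\rho$ is small
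enough, then each $D_e$ is closed in $U$, and $\mu(D_e)$ lies in the
union of finitely many of the cones $K_{e,x}$.

Let $\tau_e\in H^2_T(U)$ be the class dual to $D_e$. By
\eqref{eq: outside} we have $\eta\notin\mu(D_e)$, so $\tau_e$ lies in
the space $\mathcal K$ of Lemma~\ref{lemma: Kirwan}. Its restriction
to the orbit of $x\in Z$ is $\alpha_{i(e,x)}$ if $x\in F$, and zero
otherwise. So the $\tau_e$ are linearly independent by Step 1. On the
other hand, each critical component of $|\mu-\eta|^2$ in $U$ with
$d=1$ is labeled by $(\epsilon\beta,F)$ for some
$(\beta,F)\in\mathcal E$, because $B$ is small. By
Lemma~\ref{lemma: Kirwan}-i, the $\tau_e$ form a basis of
$\mathcal K$. Thus
$$v=\sum_{e\in\mathcal E}b_e\tau_e\quad\text{in } H^2_T(U),$$
and it suffices to show that all $b_e$ vanish.

At a regular value $\zeta\in B'$, the reduction of $D_e$ is a
symplectic suborbifold of $X_\zeta$ dual to $\tau_e$. Let
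$f_e(\zeta)\ge0$ be its symplectic volume. By \eqref{eq: DH},
\begin{equation}\label{eq: derivative}
\partial_vf(\zeta)=\sum_{e\in\mathcal E}b_ef_e(\zeta).
\end{equation}
For $x\in Z$, define $b\in\R^m$ by $b_{i(e,x)}=b_e$, and $b_j=0$ for
$j\notin I_x$. Restricting to the orbit of $x$, we get $v=L(\nu_0,b)$,
where $\nu_0$ is the projection of $v$ to $\ft_x^\perp$.

\emph{Step 3: if $b_e>0$, then $v\notin K_{e,x}$ for all
$x\in F\cap Z$.}
Otherwise $v=L(\nu_0,s')$ with $s'\ge0$ and $s'_i=0$, where
$i=i(e,x)$. Write $w=L(\nu,s)$ with $s\ge0$. Then
$w=L(\nu,s+t(s'-b))$ for all $t$. As $t$ increases from zero, the
coordinates outside $I_x$ do not decrease, and the $i$-th coordinate
decreases. At the first time when a coordinate in $I_x$ vanishes, we
contradict \eqref{eq: indispensable}.

\emph{Step 4: if some $b_e<0$, then $f(tv)<f(0)$ for small $t>0$.}
Choose $x\in Z$ at which $b$ has a negative coordinate. The affine
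space $\{s\mid L(\nu_0,s)=v\}$ has dimension $c$ and contains $b$. It
meets the open orthant, because the weights satisfy a positive
relation. So its intersection with $\R^m_{\ge0}$ is a $c$-dimensional
polyhedron which does not contain $b$. Hence $c\ge1$, and $b$ violates
the inequality of some facet. This facet lies in $\{s_i=0\}$ for an
index $i$ with $b_i<0$. Changing $e$ if necessary, we have $i=i(e,x)$
and $b_e<0$.

Let $O'$ be a compact convex neighborhood of the origin in
$O\cap\{s_i=0\}$ over which the local model of $D_e$ at $x$ is valid.
Let $g(\zeta)$ be the $(c-1)$-dimensional volume of
$O'\cap L^{-1}(\zeta)$. At regular values, $f_e$ is at least a
positive constant times $g$. After replacing $v$ by a small positive
multiple, we have $v\in B'$, and $g(v)>0$ by the choice of the facet.

The critical values in $B$ lie in finitely many linear hyperplanes.
The set $L(O')$ has interior points, so we can choose $u\in L(O')$
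outside these hyperplanes. Fix $0<t_1<t_2<1$. For small $\lambda>0$,
the segment
$$\zeta(t)=tv+\lambda u,\qquad t_1\le t\le t_2,$$
lies in $B'$ and contains only finitely many critical values. By Step
3, it misses $\mu(D_{e'})$ whenever $b_{e'}>0$. Since $O'$ is convex
and contains the origin, $g(\zeta(t))\ge t^{c-1}g(v)$. So
\eqref{eq: derivative} gives
$\partial_vf(\zeta(t))\le-\gamma\,t^{c-1}$ at the regular values on
the segment, with $\gamma>0$ independent of $t_1,t_2,\lambda$. We
integrate, and let $\lambda\to0$ and then $t_1\to0$. By continuity of
$f$,
$$f(t_2v)\le f(0)-\gamma\,t_2^c/c .$$

By Step 4 and the hypothesis, no $b_e$ is negative. The same argument
for $-v$ shows that no $b_e$ is positive.
\end{proof}

\section{Proof of Theorem~\ref{theorem: inequality}}\label{section: 3}

By Lemma~\ref{lemma: b+}, only the inequality remains to be proved. We
may assume that $V\ne0$. The convex set $\Delta$ is invariant under
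$\Pi$, and hence under $V$. The critical values lie in countably many
affine hyperplanes. Let $A\subset\Int\Delta$ be the translate of $V$
through a point outside these hyperplanes. Then almost every point of
$A$ is a regular value. Since $A/\Pi$ is compact, $f|_A$ attains its
minimum at some point $\xi$.

\emph{Step 1: there is a chamber $C$ at $\xi$ such that
$V\cap\ker\kappa_C$ has codimension at most $\delta$ in $V$.}

We use Jensen's lemma \cite[Lemma A.3]{CIL}. It says that if the sum
$h$ of a concave function and a smooth function has a strict local
minimum at $\xi$, then for every $\epsilon>0$ the points within
$\epsilon$ of $\xi$ at which $h+\ip{p}{\cdot}$ has a local minimum for
some $|p|\le\epsilon$ form a set of positive measure. By
Lemma~\ref{lemma: semiconcave}, it applies to
$h(\zeta)=f(\zeta)+|\zeta-\xi|^4$ on $A$. We obtain regular values
$\eta_j\to\xi$ in $A$ at which the gradient of $f|_A$ tends to zero,
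and the Hessian of $f|_A$ is bounded below by a number tending to
zero. We may assume that they lie in one chamber $C$ at $\xi$.

Thus the polynomial which equals $f$ on $C$ has, at $\xi$ and along
$V$, zero gradient and positive semidefinite Hessian. Fix $\eta\in C$,
and let $a$ be the limit class $[\omega_\eta]+\kappa_\eta(\xi-\eta)$.
If $c\ge2$, then by \eqref{eq: DH} the space $E=\kappa_\eta(V)$
satisfies \eqref{eq: defect}, so $\dim E\le\delta$. If $c=1$, then the
elements of $E$ have integral zero on the connected surface $X_\eta$,
so $E=0$. If $c=0$, then $H^2(X_\eta)=0$.

\medskip
From now on, fix $v\in V\cap\ker\kappa_C$. Let $G$ be the set of
points of $A$ at which $f|_A$ attains its minimum and $v$ is trivial.
It is $\Pi$-invariant, and it contains $\xi$ by
Lemma~\ref{lemma: minimum}.

\emph{Step 2: the set $G$ is closed, and $G+\R v=G$.}

Let $\zeta$ be in the closure of $G$. Then $f|_A$ is minimal at
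$\zeta$. A small ball about $\zeta$ contains a point of $G$, and hence
a regular value $\eta'$ with $\kappa_{\eta'}(v)=0$. So $\zeta\in G$ by
Lemma~\ref{lemma: minimum}. Near a point of $G$ we have
$\partial_vf=0$ at all regular values, so the Lipschitz function $f$
is constant in the direction $v$ there. Therefore, $G$ meets each line
parallel to $v$ in an open and closed subset.

\emph{Step 3: we have $v\perp\ft_x$ for every $x\in\tM$.}

Suppose that the closed set $\{x\mid v\not\perp\ft_x\}$ is nonempty.
Its image $\Gamma$ under $\mu$ is closed, $\Pi$-invariant and disjoint
from $G$. Since $G/\Pi$ is compact, the distance between $\Gamma$ and
$G$ is attained at some $\mu(x)$ and $\zeta\in G$, where
$v\not\perp\ft_x$. Put $\beta=\mu(x)-\zeta\ne0$. By Step 2,
$\beta\perp v$. The points $[1,\nu,0]$ of the local model at $x$ have
the same stabilizer as $x$, so $\beta\in\ft_x$. Since $-\beta\in K_x$,
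some weight satisfies $\ip{\alpha_j}{\beta}<0$.

Let $y=[1,0,z]$, where $z_j$ is small and nonzero and the other
coordinates of $z$ vanish. Then $\mu(y)$ is nearer to $\zeta$ than
$\mu(x)$ is. So $v$ is orthogonal to
$\ft_y=\ft_x\cap\alpha_j^\perp$. But $\ft_x=\ft_y+\R\beta$, and hence
$v\perp\ft_x$, a contradiction.

\emph{Step 4: we have $v\perp\ft_0$.}

Let $b\in\pi_1(T)\subset\ft$ have a null-homotopic orbit loop in $M$.
This loop is also null-homotopic in $\tM$, and so in
$U=\{|\mu-\eta|<\rho\}$ for large $\rho$. By Step 3 and
Lemma~\ref{lemma: Kirwan}-ii, $v=0$ in $H^2_T(U)$. By the exact
sequence
$$\pi_2(U\times_TET)\to\pi_2(BT)=\pi_1(T)\to\pi_1(U),$$
the element $b$ comes from a sphere in $U\times_TET$. Evaluating $v$
on this sphere gives $\ip{v}{b}=0$.

\medskip
By Steps 1 and 4, $\dim\ft_\ham^\perp-\delta\le\dim\ft_0^\perp$. This
is the required inequality.\qed

\medskip
When the defect vanishes, the conclusion of Frankel's theorem holds
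for every subtorus.

\begin{corollary}
Assume that $\delta=0$; for instance, that $\dim T\ge n-1$, or that
$\dim T=n-2$ and one regular reduced space has $b^+=1$. Then the
following are equivalent for a subtorus $H$ of $T$: its action is
Hamiltonian; it has a fixed point; its orbit map is null-homotopic.
\end{corollary}

\begin{proof}
Each condition implies the next. The last one gives $H\subset T_0$,
and $T_0=T_\ham$ by Theorem~\ref{theorem: inequality}.
\end{proof}

\section{Proofs of Theorems~\ref{theorem: sharp}
and~\ref{theorem: isolated}}\label{section: 4}

Both theorems come from one construction. Let $\Pi\subset\Z^\ell$ be a
subgroup of finite index, and let $(W',\omega')$ be a point or a
symplectic two-torus. Put
$$W=\R^\ell/\Pi\times\R^\ell/\Z^\ell\times W',\qquad
\omega_W=\sum_i d\xi_i\wedge d\theta_i+\omega' .$$
The torus $T^\ell=\R^\ell/\Z^\ell$ acts by translating $\theta$, and
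none of its circle subgroups is Hamiltonian. Let $\mathcal S$ be the
additive group of real symmetric matrices $S$ with
$S\Pi\subset\Z^\ell$. It acts on $W$ by the equivariant
symplectomorphisms
$$\sigma_S(\xi,\theta,w')=(\xi,\theta+S\xi,w').$$
Let $W_S$ be the quotient of $\R\times W$ by
$(t,w)\sim(t+1,\sigma_Sw)$. We give $\R\times W_S$ the symplectic form
$du\wedge dt+\omega_W$, where $u$ is the first coordinate.

Following Voronoi, call a quadratic form on $\R^\ell$ \emph{principal}
if it is
$$Q(m)=\sum_{0\le i<j\le\ell}q_{ij}(m_i-m_j)^2,
\qquad q_{ij}>0,\quad m_0=0 .$$
The matrices of such forms make up an open cone. The hyperplanes
$m_i-m_j\in\Z$, $0\le i<j\le\ell$, cut out the \emph{standard
triangulation} of $\R^\ell$. Its maximal simplices are unimodular, and
there are $\ell!$ of them modulo $\Z^\ell$. If we replace each square
in $Q$ by its piecewise linear interpolation at the integers, we get a
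convex function which equals $Q$ on $\Z^\ell$ and whose domains of
linearity are these simplices. So this is the Delaunay triangulation
of $Q$. That is, the sets of lattice points which are $Q$-nearest to
some point of $\R^\ell$ are exactly the vertex sets of its simplices.

We say that $S\in\mathcal S$ is of \emph{type I} if $S=Q^{-1}$ with
$Q$ principal. We say that it is of \emph{type II} if
$S=\lambda\gamma\gamma^\top$ with $\lambda>0$ and $\gamma\in\Z^\ell$
primitive.

\begin{lemma}\label{lemma: cap}
Let $S$ be of type I or II. There is a connected symplectic
$T^\ell$-manifold $Y_S$ with an invariant proper function $u$, bounded
below, such that $\{u>0\}$ is isomorphic to $(0,\infty)\times W_S$.
Let $H\subset T^\ell$ be a subtorus.
\begin{enumerate}
\item[i.] If $S$ is of type I and $\fh$ lies in none of the
hyperplanes $m_i=m_j$, $0\le i<j\le\ell$, then $Y_S^H$ consists of
$\ell!\,[\Z^\ell:S\Pi]$ copies of $W'$.
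\item[ii.] If $S$ is of type II and $\fh\not\subset\R\gamma$, then
$Y_S^H$ is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
The factor $W'$ plays no role, and we omit it. On the covering of
$\R\times W_S$ on which $\xi\in\R^\ell$, put
$$s=u+\tfrac12\ip{S\xi}{\xi},\qquad\vartheta=\theta-tS\xi .$$
The coordinates $(\xi,s;\vartheta,t)$ identify this covering with
$\R^{\ell+1}\times T^{\ell+1}$, and the symplectic form becomes
$\sum d\xi_i\wedge d\vartheta_i+ds\wedge dt$. An element $p\in\Pi$
acts by
$$(\xi,s;\vartheta,t)\mapsto
\bigl(\xi+p,\ s+\ip{Sp}{\xi}+\tfrac12\ip{Sp}{p};\
\vartheta-tSp,\ t\bigr).$$
This is an integral affine map of $(\xi,s)$ together with the
contragredient automorphism of $T^{\ell+1}$.

Define a locally polyhedral convex set $P\subset\R^{\ell+1}$ by
\begin{align*}
s&\ge\ip{m}{\xi}-\tfrac12Q(m)\quad\text{for all } m\in\Z^\ell
&&\text{(type I)},\\
s&\ge j\ip{\gamma}{\xi}-j^2/2\lambda\quad\text{for all } j\in\Z
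&&\text{(type II)}.
\end{align*}
These conditions are equivalent to
$$u\ge-\tfrac12\min_mQ(m-S\xi)\qquad\text{and}\qquad
u\ge-\tfrac1{2\lambda}\min_j\bigl(j-\lambda\ip{\gamma}{\xi}\bigr)^2,$$
respectively. So $P$ is $\Pi$-invariant, its interior contains
$\{u>0\}$, and $u$ is bounded below on it. The inward normals of the
facets through a boundary point are the vectors $(-m,1)$, where $m$
runs over the vertices of a simplex. This is a simplex of the standard
triangulation for type I, and of the subdivision of $\R\gamma$ by
$\Z\gamma$ for type II. In both cases the normals are part of a basis
of $\Z^{\ell+1}$.

Hence the symplectic cut of $P\times T^{\ell+1}$ along the facets of
$P$ is a smooth symplectic toric manifold \cite{KL}. The action of
$\Pi$ descends to it, commutes with $T^\ell$, and is free and proper
because it translates $\xi$. Let $Y_S$ be the quotient.

The span of the normals $(-m,1)$ at a face meets $\R^\ell\times0$ in
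the direction space of the corresponding simplex. So the points over
this face are fixed by $H$ if and only if $\fh$ is parallel to the
simplex. This proves ii. In case i, only the vertices of $P$
contribute. They correspond to the maximal simplices, on which
$p\in\Pi$ acts as the translation by $Sp$.
\end{proof}

\begin{lemma}\label{lemma: gluing}
Let $H\subset T^\ell$ be a nontrivial subtorus, and let $\mathcal G$
be the group of $H$-equivariant symplectomorphisms of $W$. Let
$S_1,\dots,S_q$ be of type I or II. Assume that
$\sigma_{S_1+\dots+S_q}$ is a product of $g$ commutators in
$\mathcal G$. Then $H$ acts effectively and symplectically on a closed
connected manifold of dimension $\dim W+2$, with fixed set
$\bigsqcup_jY_{S_j}^H$ and with no Hamiltonian circle subgroup.
\end{lemma}

\begin{proof}
Let $\Sigma$ be an open surface of genus $g$ with $q$ ends. Choose an
area form for which each end is $(0,1)\times\R/\Z$ with the form
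$du\wedge dt$, where $u$ increases toward the inside of $\Sigma$. Both
$\prod\sigma_{S_j}$ and its inverse are products of $g$ commutators.
So there is a flat $W$-bundle over $\Sigma$ with structure group
$\mathcal G$ whose restriction to the $j$-th end is
$(0,1)\times W_{S_j}$. The sum of $\omega_W$ and the area form is an
$H$-invariant symplectic form on it. Glue in the subset $\{u<1\}$ of
$Y_{S_j}$ along the $j$-th end. The result is closed and connected,
and it contains $W$ as an invariant symplectic submanifold. So the
action is effective, and no circle subgroup is Hamiltonian.
\end{proof}

\begin{example}\label{example: commutator}
Let $W'=\R^2/\Z^2$ with $\omega'=N\,dx\wedge dy$, where $N$ is a
positive integer. For $p\in\Z^\ell$, the maps
\begin{align*}
\varphi_p(\xi,\theta,x,y)&=(\xi,\ \theta-Nyp,\ x+\ip{p}{\xi},\ y),\\
\psi_p(\xi,\theta,x,y)&=(\xi,\ \theta+Nxp,\ x,\ y+\ip{p}{\xi})
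\end{align*}
are $T^\ell$-equivariant symplectomorphisms of $W$ which commute with
every $\sigma_S$. The $\varphi_p$ commute with each other, and so do
the $\psi_p$. With the convention $[g,h]=ghg^{-1}h^{-1}$, direct
calculation gives
$$[\psi_p,\varphi_q]=\sigma_{N(pq^\top+qp^\top)}.$$
The twist $J(x,y)=(x+y,y)$ of $W'$ commutes with $\varphi_p$ and
$\sigma_S$. It follows that
\begin{equation}\label{eq: commutators}
[\psi_p\varphi_q,\varphi_p\psi_q^{-1}]=\sigma_{2N(pp^\top+qq^\top)},
\qquad [J\psi_p,\varphi_p]=\sigma_{2Npp^\top}.
\end{equation}
\end{example}

\begin{proof}[Proof of Theorem~\ref{theorem: sharp}]
First, let $r=k=n-2$. Take $\ell=r$, $\Pi=\Z^r$, $H=T^r$, and $W'$ as
in Example~\ref{example: commutator} with $N=1$. There are
$p_1,\dots,p_r\in\Z^r$ such that $S=2\sum p_jp_j^\top$ is of type I.
Indeed, real vectors for which $S^{-1}$ is principal exist, and this
condition is open and invariant under scaling.

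Group the $p_j$ in pairs and apply the first formula of
\eqref{eq: commutators}. If $r$ is odd, apply the second formula to
the remaining vector. This writes $\sigma_S$ as a product of
$g=\lceil r/2\rceil$ commutators. Lemmas~\ref{lemma: cap} and
\ref{lemma: gluing} give a $T^r$ action on a closed manifold
$M^{2r+4}$ which has fixed points and trivial $T_\ham$.

All the holonomies preserve $\xi$. So $\xi$ is the generalized moment
map, and the group of periods is $\Z^r$. Over $\xi=0$, only the facet
of $P$ with $m=0$ occurs. Hence $0$ is a regular value, and $Y_S$
contributes the product of a disk and $W'$ to the reduced space $X_0$.
The maps $\varphi_p$ and $\psi_p$ induce the identity on the reduction
$W'$ of $W$ at $0$. Thus $X_0$ is a $W'$-bundle over the closed
surface of genus $g$. It is trivial if $r$ is even. If $r$ is odd, it
has holonomy $J^{\pm1}$ along one standard generator and trivial
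holonomy along the others. In both cases $b_1(X_0)=r+2$. Translation
of $x$ is a free circle action on $X_0$, so the Euler characteristic
and the signature vanish. Therefore $b^+(X_0)=b_1(X_0)-1=r+1$, and
$\delta=r$ by Lemma~\ref{lemma: b+}.

In general, take $M\times(S^2)^{k-r}\times\C P^j$ with $j=n-k-2$,
where $T^{k-r}$ rotates the spheres and the action on $\C P^j$ is
trivial. There are fixed points, and $T_\ham=T^{k-r}$. The regular
reduced spaces are $X\times\C P^j$, where $X$ is a regular reduced
space of $M$, so we are done if $j=0$. Let $j\ge1$. The limit classes
are $a+h$, where $a$ is a limit class on $X$ and $h$ is the symplectic
class of $\C P^j$. Write a degree two class as $e=e'+\lambda a+th$
with $e'\in a^\perp\subset H^2(X)$. The second derivative of
$\log\int(a+h+\epsilon e)^{j+2}$ at $\epsilon=0$ is
$$2\,\frac{\int_Xe'^2}{\int_Xa^2}-2\lambda^2-jt^2 .$$
This quadratic form is nondegenerate with $r$ positive squares, and it
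is nonnegative on any subspace satisfying \eqref{eq: defect}. So
$\delta\le r$, and equality holds by
Theorem~\ref{theorem: inequality}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: isolated}]
Take $\ell=n-1\ge2$, and let $W'$ be a point. Let $Q$ be the principal
form with all $q_{ij}=1$, and put $\Pi=Q\Z^\ell$ and $S_1=Q^{-1}$.
Then $S_1\Pi=\Z^\ell$.

Call a basis $e_1,\dots,e_\ell$ of $\Z^\ell$ \emph{adapted} if $\Pi$
is generated by positive multiples $d_ie_i^*$ of the dual basis. One
exists by the Smith normal form. It stays adapted if $e_\ell^*$ is
replaced by $e_\ell^*+jd_1e_1^*$ for any $j\in\Z$. So we can choose it
so that $\fh=\ker e_\ell^*$ is none of the hyperplanes $m_i=m_j$. Let
$H$ be the corresponding $(n-2)$-torus. By Lemma~\ref{lemma: cap}-i,
it has exactly $(n-1)!$ fixed points in $Y_{S_1}$.

We now work in the adapted coordinates. Then
$W=\prod_i(\R/d_i\Z\times\R/\Z)$, and $H$ translates
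$\theta_1,\dots,\theta_{\ell-1}$. The group $\mathcal S$ is the
lattice of symmetric matrices with
$\gcd(d_i,d_j)S_{ij}\in\Z$ for all $i,j$. Let
$$\mathcal S_0=\{S\in\mathcal S\mid
\sigma_S\in[\mathcal G,\mathcal G]\}.$$
We claim that this subgroup has finite index. Note that $\mathcal G$
contains $SL_2(\Z)$, acting on the last factor of $W$ in the
coordinates $x=\xi_\ell/d_\ell$ and $y=\theta_\ell$.
\begin{enumerate}
\item[i.] For $S=e_\ell e_\ell^\top$, the map $\sigma_S$ lies in
$SL_2(\Z)$, whose abelianization has order $12$. So
$12S\in\mathcal S_0$.
\item[ii.] For $S=e_ie_\ell^\top+e_\ell e_i^\top$ with $i<\ell$, the
element $-1\in SL_2(\Z)$ conjugates $\sigma_S$ to its inverse. So
$2S\in\mathcal S_0$.
\item[iii.] For $S=e_ie_j^\top+e_je_i^\top$ with $i,j<\ell$, apply
Example~\ref{example: commutator} with the last factor in the role of
$W'$ and with $N=d_\ell$. It gives $d_\ell S\in\mathcal S_0$.
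\end{enumerate}
These matrices span the space of symmetric matrices, which proves the
claim.

The group $\mathcal S$ is generated by the type II matrices
$$\frac{e_ie_i^\top}{d_i}\qquad\text{and}\qquad
\frac{(e_i+e_j)(e_i+e_j)^\top}{\gcd(d_i,d_j)},\quad i<j .$$
All of them satisfy the condition $\fh\not\subset\R\gamma$ of
Lemma~\ref{lemma: cap}-ii, except $e_1e_1^\top/d_1$ when $\ell=2$. We
replace this one by $\gamma\gamma^\top/d_1$, where
$\gamma=e_1+jd_1e_2$ and $j=[\mathcal S:\mathcal S_0]$. The difference
lies in $j\mathcal S\subset\mathcal S_0$. So the finite group
$\mathcal S/\mathcal S_0$ is generated by type II matrices $S$ with
$Y_S^H=\emptyset$. Generators of a finite group generate it as a
monoid. Hence there are such matrices $S_2,\dots,S_q$ with
$S_1+S_2+\dots+S_q\in\mathcal S_0$. Lemma~\ref{lemma: gluing} now
gives the required action, on a manifold of dimension $2\ell+2=2n$.

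Finally, let $n=3$. In the original coordinates,
$\Pi=\{\xi\in\Z^2\mid\xi_1\equiv\xi_2\bmod3\}$. So a basis is adapted
as soon as one of its vectors is congruent to $\pm(1,-1)$ modulo $3$.
Extend $e_1=(a,-b)$ to a basis $e_1,e_2$. If $e_1$ does not satisfy
this congruence, then $e_2+je_1$ does for some $j$. Also, $e_1$ lies
on none of the lines $m_1=0$, $m_2=0$, $m_1=m_2$. Hence we may take
$\fh=\R e_1$. The weights at a fixed point are the coefficients of
$(e_1,0)$ in the basis of inward normals. For the triangle with
vertices $(0,0)$, $(1,0)$, $(1,1)$, we have
$$(a,-b,0)=a\,(0,0,1)-(a+b)\,(-1,0,1)+b\,(-1,-1,1).$$
The other triangle is the negative of this one up to translation, so
it gives the opposite weights.
\end{proof}

\end{document}
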